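\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Con}{Conjecture}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\newtheorem{Def}{Definition}
\newtheorem{Example}{Example}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mc}{\mathcal}
\newcommand{\ba}{\mathbf{a}}

\begin{document}
\title[Quadratic form primes in progressions of large modulus]{Primes represented by a binary quadratic form in progressions of modulus up to $x^{1-\epsilon}$, and the prime divisors of $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the primes $p\le x$ represented by a given binary quadratic form have the expected count in the progression $1\bmod d$ for almost all $d\le x^{1-\epsilon}$. The same holds for every Chebotarev class in a Galois extension of $\Q$ that is abelian over a quadratic field. The Riemann hypothesis for Dedekind zeta functions gives such a count only for $d<x^{1/2}$.
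\par For these primes we prove that the prime divisors of $p-1$ follow the Poisson--Dirichlet law, and that their number is even half of the time. The proof combines a recent bilinear estimate of OpenAI with bounds for shifted convolution sums of cusp form coefficients.
\end{abstract}

\maketitle

\section{Introduction}
The odd primes of the form $u^2+v^2$ are singled out by a congruence. For most binary quadratic forms no such description exists. For instance, Gauss proved that $p=u^2+27v^2$ if and only if $p\equiv1\bmod 3$ and $2$ is a cube modulo $p$. This is a condition on the Frobenius class of $p$ in the non-abelian field $\Q(\zeta_3,2^{1/3})$.

Let $E/\Q$ be a finite Galois extension with group $G$, and let $C$ be a conjugacy class of $G$. We write $\mc P_C$ for the set of odd unramified primes with Frobenius class $C$, and put
\[ \pi_C(x;d)=\#\{p\le x:\ p\in\mc P_C,\ p\equiv1\bmod d\}. \]
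With $G_d=\Gal(E/E\cap\Q(\zeta_d))$ we define
\[ \delta_C(d)=\frac{|C\cap G_d|}{|G_d|},\qquad \mc E_C(x;d)=\pi_C(x;d)-\delta_C(d)\frac{\pi(x)}{\varphi(d)}. \]
For fixed $d$, Chebotarev's theorem says that $\mc E_C(x;d)=o(\pi(x))$. The conjecture of Elliott and Halberstam \cite{EH}, carried over to this setting, predicts in particular the following.

\begin{Con}\label{con:EH}
Let $\epsilon>0$. Uniformly for $1\le D\le x^{1-\epsilon}$ we have
\[ \sum_{D<d\le 2D}|\mc E_C(x;d)|=o(\pi(x)),\qquad x\to\infty. \]
\end{Con}

Theorems of Bombieri--Vinogradov type \cite{MM} stop at or before $D=x^{1/2}$. So does the Riemann hypothesis for Dedekind zeta functions, of which a proof has recently been reported (see the account in \cite{Fair}). It gives $\mc E_C(x;d)\ll x^{1/2}\log x$, and this is trivial once $d>x^{1/2}$.

Large moduli govern the factorization of $p-1$. Let $U_1,U_2,\ldots$ be independent and uniform on $[0,1]$. The \emph{Poisson--Dirichlet law} is the law of the decreasing rearrangement of
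\begin{equation}\label{eq:GEM}
U_1,\quad (1-U_1)U_2,\quad (1-U_1)(1-U_2)U_3,\ \ldots.
\end{equation}
Let $P_1(h)\ge P_2(h)\ge\cdots$ be the prime factors of $h$ with multiplicity, followed by ones.

\begin{Con}\label{con:PD}
Let $p$ be chosen uniformly from the primes $p\le x$ in $\mc P_C$. As $x\to\infty$, the finite-dimensional distributions of $\big(\log P_i(p-1)/\log(p-1)\big)_{i\ge1}$ converge to those of the Poisson--Dirichlet law.
\end{Con}

For $E=\Q$ this is the conjecture of Ford, Konyagin and Luca \cite{FKL}, proved by OpenAI \cite{OA1}. Our concern is with non-abelian conditions.

\begin{Def}
The field $E$ is of \emph{dihedral type} if $G$ has an abelian subgroup of index at most $2$.
\end{Def}

Let $Q$ be a primitive integral binary quadratic form of non-square discriminant that is not negative definite. With finitely many exceptions, the primes represented by $Q$ form a set $\mc P_C$, where $E$ is the associated narrow ring class field (see \cite[\S9]{Cox} for the definite case). This field is of dihedral type. So is the splitting field of any cubic polynomial, and of any polynomial $X^4-a$.

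\subsection{Progressions of large modulus}
\begin{Thm}\label{thm:EH}
Conjecture \ref{con:EH} holds for every field of dihedral type and every class $C$. In particular, it holds for the primes represented by $Q$.
\end{Thm}

Taking $x=D^{1+\epsilon}$, and noting that $\delta_C(d)$ is either zero or at least $1/|G|$, we obtain the following.

\begin{Cor}
Let $E$ be of dihedral type and $\epsilon>0$. For all $d$ with $\delta_C(d)>0$, apart from a set of density zero, there is a prime $p\equiv 1\bmod d$ in $\mc P_C$ with $p\le d^{1+\epsilon}$.
\end{Cor}

The next result applies to sparse sets of moduli, such as primes.

\begin{Thm}\label{thm:sparse}
Let $E$ be of dihedral type and fix $\epsilon,\eta,A>0$. For $x$ sufficiently large, and every set $\mc D$ of integers $d\le x^{1-\epsilon}$ without prime factors between $\exp((\log x)^{0.1})$ and $\exp((\log x)^{0.2})$, we have
\[ \sum_{d\in\mc D}|\mc E_C(x;d)|\le \eta\,\pi(x)\sum_{d\in \mc D}\frac1{\varphi(d)}+\frac{x}{(\log x)^A}. \]
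\end{Thm}

\subsection{The prime divisors of $p-1$}
\begin{Thm}\label{thm:PD}
Conjecture \ref{con:PD} holds for every field of dihedral type and every class $C$. In particular, for fixed $u\ge1$, the primes with $P_1(p-1)\le p^{1/u}$ have relative density $\rho(u)$ among the primes represented by $Q$, where $\rho$ is Dickman's function.
\end{Thm}

As usual, $\Omega(h)$ is the number of prime factors of $h$ counted with multiplicity.

\begin{Thm}\label{thm:parity}
If $E$ is of dihedral type, then
$\sum_{p\le x,\ p\in\mc P_C}(-1)^{\Omega(p-1)}=o(\pi(x))$.
\end{Thm}

\begin{Rem}
Theorem \ref{thm:EH} is weaker than a full Elliott--Halberstam estimate: it treats only the residue class $1$, and it saves $o(1)$ and not a power of $\log x$. We do not prove either conjecture for arbitrary $G$; the obstacle is described in Remark \ref{rem:limit}. Besides classical tools, the proofs use the three theorems quoted in Sect.\,\ref{sec:further}, two of which come from recent preprints. No Riemann hypothesis is used.
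\end{Rem}

\section{Preliminaries}
From now on $E$ is of dihedral type, $0<\epsilon<1$, and $x$ is large. Implied constants may depend on $E$. We write $\LL=\log x$, $\tau$ for the divisor function, and $P^-(n)$ for the least prime factor of $n$, with $P^-(1)=\infty$. We often use that $\sum_{n\le y}\tau(n)^k\ll_k y(\log 2y)^{2^k-1}$.

\subsection{The characters of $G$}
An irreducible character $\chi$ of $G$ has degree $1$ or $2$. In degree $1$ we identify it with a primitive Dirichlet character. In degree $2$ it is induced from a finite-order Hecke character of a quadratic field. By Hecke and Maass \cite{Maass}, $L(s,\chi)$ is then the $L$-function of a primitive cusp form, which is either holomorphic of weight $1$ or a Maass form of eigenvalue $1/4$.

Let $\lambda_\chi$, $\mu_\chi$ and $\Lambda_\chi$ be the Dirichlet coefficients of $L(s,\chi)$, $1/L(s,\chi)$ and $-L'(s,\chi)/L(s,\chi)$. Then $|\lambda_\chi|,|\mu_\chi|\le\tau$ and $|\Lambda_\chi|\le2\Lambda$. In degree $2$, if $\varpi$ is the nebentypus, we have the Hecke relation
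\begin{equation}\label{eq:hecke}
\lambda_\chi(em)=\sum_{g\mid(e,m)}\mu(g)\varpi(g)\lambda_\chi(e/g)\lambda_\chi(m/g).
\end{equation}

Write the indicator function of $C$ as $\sum_\chi c_\chi\chi$, and put
\[ m_C(n)=\sum_{\chi(1)=1}c_\chi\chi(n). \]
Let $q$ be the least common multiple of the conductors $f_\chi$ of the characters of degree $1$. Then $m_C$ is bounded and has period $q$.

\begin{Lem}\label{lem:delta}
We have $\delta_C(d)=\sum_{\chi(1)=1,\ f_\chi\mid d}c_\chi$.
\end{Lem}
\begin{proof}
As $G_d$ is normal, the mean of $\chi$ over $G_d$ is zero unless $\chi$ factors through $G/G_d$. It factors in this way precisely when it is a Dirichlet character of conductor dividing $d$, and the mean is then $1$.
\end{proof}

\begin{Example}
For $Q=u^2+27v^2$ we have $G=S_3$ and $C=\{1\}$. The indicator of $C$ is $(1+\chi_{-3}+2\chi)/6$, with $\chi$ of degree $2$. Thus $\delta_C(d)$ equals $1/3$ if $3\mid d$, and $1/6$ otherwise.
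\end{Example}

\subsection{Rough numbers}
Put
\[ W=\exp(\LL^{0.24}),\qquad V=\prod_{p\le W}\Big(1-\frac1p\Big). \]
We call $n$ \emph{rough} if $P^-(n)>W$. The indicator function $R$ of the rough numbers is completely multiplicative. We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in the following form.

\begin{Lem}\label{lem:FL}
Let $2\le z\le y$ and $s=\log y/\log z$. Let $\mc Q$ be a set of primes $p\le z$ and put $\Pi=\prod_{p\in\mc Q}(1-1/p)$.\\
{\rm 1)} There are real numbers $|\xi_e|\le1$, supported on the squarefree $e\le y$ composed of primes in $\mc Q$, such that $\nu(n)=\sum_{e\mid n}\xi_e$ majorizes the indicator function of the integers without prime factors in $\mc Q$, and $\Pi\le\sum_e\xi_e/e\le(1+O(\exp(-s)))\Pi$.\\
{\rm 2)} If one residue class modulo each $p\in\mc Q$ is removed from an interval of length $T$, then $(1+O(\exp(-s)))T\Pi+O(y)$ integers remain.
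\end{Lem}

Let $U=x^{1/100}$, and let $\nu_0$ be the majorant for $y=U$ and $\mc Q=\{p\le W\}$. The two parts together give
\begin{equation}\label{eq:nu0}
0\le\nu_0-R\le\tau,\qquad \sum_{n\le x}(\nu_0(n)-R(n))\ll x\exp(-\LL^{1/2}).
\end{equation}

Let $\Psi$ be a fixed smooth function with compact support in $(0,1)$ and $0\le\Psi\le1$. Our basic object is the difference between the primes in $\mc P_C$ and a model for them:
\[ \Delta(n)=\Big(1_{\mc P_C}(n)\log n-\frac{m_C(n)R(n)}{V}\Big)\Psi\Big(\frac nx\Big). \]
Note that $\Delta(n)\ll\LL$. The model is easy to count in progressions.

\begin{Lem}\label{lem:model}
Uniformly for $d\le x^{1-\epsilon}$,
\[ \frac1V\sum_{n\equiv1\bmod d}m_C(n)R(n)\Psi\Big(\frac nx\Big)=(\delta_C(d)+o(1))\frac{x}{\varphi(d)}\int_0^1\Psi(t)\,dt. \]
\end{Lem}
\begin{proof}
Put $k=[d,q]$. A rough $n\equiv1\bmod d$ is coprime to $k$. For a reduced class $a\bmod k$, Lemma \ref{lem:FL}.2 with $y=x^{\epsilon/2}$ and partial summation give
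\[ \sum_{n\equiv a\bmod k}R(n)\Psi\Big(\frac nx\Big)=(1+o(1))\frac xk\prod_{p\le W,\ p\nmid k}\Big(1-\frac1p\Big)\int\Psi=(1+o(1))\frac{xV}{\varphi(k)}\int\Psi. \]
In the last step we used that $k$ has at most $\LL$ prime factors exceeding $W$. There are $\varphi(k)/\varphi(d)$ reduced classes $a\equiv1\bmod d$. The mean over them of a character $\chi$ of degree $1$ is $1$ if $f_\chi\mid d$, and $0$ otherwise. Now apply Lemma \ref{lem:delta}.
\end{proof}

\subsection{Markings}
The following weights were introduced in \cite{OA1,OA2}. For fixed $a\in(0.1,0.2)$, the \emph{block} of $a$ is the set of primes in $[\exp(\LL^a),\exp(2\LL^a)]$, and $\omega_a(h)$ is the number of primes of this block that divide $h$. The sum of the reciprocals of the primes in a block tends to $\log2$. For large $x$, the blocks of finitely many distinct exponents are disjoint and lie between $\exp(\LL^{0.1})$ and $\exp(\LL^{0.2})$.

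\begin{Def}
A \emph{marking} of size $K$ is a fixed set $\ba$ of $K$ numbers in $(0.1,0.2)$. The primes in its blocks are the \emph{marked primes}. We put
\[ w_\ba(h)=\prod_{a\in\ba}\omega_a(h)2^{1-\omega_a(h)}, \]
so that $0\le w_\ba\le1$. A function $F$ is \emph{$\ba$-invariant} if $F(ph)=F(h)$ for all $h\ge1$ and all marked primes $p$.
\end{Def}

\begin{Lem}\label{lem:poisson}
Fix distinct $a_1,\ldots,a_N\in(0.1,0.2)$ and a bounded function $\phi\ge0$ on $\mathbb Z_{\ge0}^N$. Put $\phi[h]=\phi(\omega_{a_1}(h),\ldots,\omega_{a_N}(h))$. Let $\bar\phi$ be the expectation of $\phi$ at $N$ independent Poisson variables of mean $\log2$.\\
{\rm 1)} The mean of $\phi[d]$ over $D<d\le2D$ is $\bar\phi+o(1)$, uniformly for $D\ge x^\epsilon$.\\
{\rm 2)} Let $z\in\{W,x^{\epsilon/2}\}$. Uniformly for the $d\le x^{1-\epsilon}$ without prime factors in these $N$ blocks,
\[ \sum_{\substack{1<n\le x,\ n\equiv1\bmod d\\ P^-(n)>z}}\phi[n-1]\ll(\bar\phi+o(1))\frac{x}{\varphi(d)\log z}, \]
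with an absolute implied constant.
\end{Lem}
\begin{proof}
Let $k$ denote a product of a bounded number of distinct primes from the blocks, so that $k=x^{o(1)}$. Suppose that a random integer $h$ is divisible by each such $k$ with probability $(1+o(1))/k$, uniformly. Then the joint factorial moments of the $\omega_{a_i}(h)$ tend to those of independent Poisson variables of mean $\log2$. By the method of moments the expectation of $\phi[h]$ tends to $\bar\phi$. This proves 1).

For 2), take $\nu$ from Lemma \ref{lem:FL}.1 with $y=x^{\epsilon/2}$ and $\mc Q=\{p\le z:p\nmid d\}$. The number $\sigma=\sum_e\xi_e/e$ satisfies
\[ \LL^{-1}\ll\sigma\ll \frac{d}{\varphi(d)\log z}. \]
Put $T=(x-1)/d\ge x^\epsilon/2$. Since $\sum_{(e,k)>1}|\xi_e|/e\ll\LL\exp(-\LL^{0.1})$, we have
\[ \sum_{h\le T,\ k\mid h}\nu(1+dh)=\frac Tk\sum_{(e,k)=1}\frac{\xi_e}{e}+O(y)=(1+o(1))\frac{T\sigma}{k}. \]
Hence the first paragraph applies to an integer $h\le T$ chosen with probability proportional to $\nu(1+dh)$. As $\phi[dh]=\phi[h]$, the sum in 2) is at most $(\bar\phi+o(1))T\sigma$.
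\end{proof}

For $\phi$ and $d$ as in part 2), the two choices of $z$ together yield
\begin{equation}\label{eq:upper}
\sum_{n\equiv1\bmod d}|\Delta(n)|\,\phi[n-1]\ll(\bar\phi+o(1))\frac{x}{\varphi(d)},
\end{equation}
where the implied constant depends only on $E$ and $\epsilon$. We also record that a Poisson variable $Z$ of mean $\log2$ satisfies
\begin{equation}\label{eq:kappa}
\mathbb E\big(Z2^{1-Z}\big)=\kappa,\qquad \mathbb E\big((-1)^ZZ2^{1-Z}\big)=-\frac\kappa2,\qquad\text{where }\kappa=\frac{\log2}{\sqrt2}.
\end{equation}

\section{Further preliminaries}\label{sec:further}
This section states the three deeper results on which the proof relies.

\subsection{A bilinear estimate}
The next result is \cite[Lemma 10.2]{OA2}, which rests on \cite[Theorem 3.1]{OA1}. We give it in the form recorded in \cite[Sect.\,4]{OA3}. The weight used there is $w_\ba$ times a factor that is independent of $h$ and tends to $(\log2)^{-K}$.

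\begin{Thm}[OpenAI]\label{thm:typeII}
Fix $\delta,B,A>0$. Let $H_1,H_2\ge x^\delta$ with $X=H_1H_2\asymp x$. Let $(\alpha_m)$ and $(\beta_n)$ be bounded by $\LL^B$ and supported on the rough numbers in an interval $I\subseteq[H_1,2H_1]$ and in $[H_2,2H_2]$, respectively. Suppose that for all fixed $A_1,A_2,A_3>0$,
\begin{equation}\label{eq:criterion}
\sum_m\alpha_m\psi(m)m^{it}\ll H_1\LL^{-A_1},
\end{equation}
uniformly in $I$, in the Dirichlet characters $\psi$ of modulus at most $\LL^{A_2}$, and in $|t|\le2X\LL^{A_3}$. If $K$ is large enough in terms of the fixed data, then for every marking $\ba$ of size $K$ and every $\ba$-invariant $F$ with $|F|\le1$,
\[ \sum_{m,n}\alpha_m\beta_nF(mn-1)w_\ba(mn-1)\ll X\LL^{-A}. \]
The implied constant depends only on the fixed data, on $\ba$ and on the constants in \eqref{eq:criterion}.
\end{Thm}

\subsection{A zero-free half-plane}
Put $\theta=10^{-6}$. The following is \cite[Theorem 1.2]{OA2}.

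\begin{Thm}[OpenAI]\label{thm:zerofree}
The $L$-function of a finite-order Hecke character of a cyclotomic field containing $\zeta_{12}$ has no zero with $\Re s>1-\theta$.
\end{Thm}

Let $\chi$ be an irreducible character of $G$ and $\psi$ a Dirichlet character. Then $L(s,\chi\otimes\psi)$ is the $L$-function of a finite-order Hecke character of $\Q$ or of a quadratic field. It is entire if $\chi$ has degree $2$, since $\chi\otimes\psi$ is irreducible. Its base change to a suitable cyclotomic field is a product of Hecke $L$-functions, one of which is $L(s,\chi\otimes\psi)$, and all of which are holomorphic away from $s=1$. It does not vanish at $s=1$, so it has no zero with $\Re s>1-\theta$.

By orthogonality of the characters modulo $d$, Lemma \ref{lem:delta} and the explicit formula (as in \cite[Theorem 5.15]{IK}), it follows that
\begin{equation}\label{eq:smalld}
\mc E_C(x;d)\ll x^{1-\theta}\LL^2\qquad(d\le x).
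\end{equation}

\begin{Lem}\label{lem:cancel}
Let $\alpha=\mu_\chi R$ if $\chi$ has degree $1$, and $\alpha=\Lambda_\chi R$ if $\chi$ has degree $2$. Let $\psi$ have modulus at most a fixed power of $\LL$. Then
\begin{equation}\label{eq:cancel}
\sum_{m\le y}\alpha(m)\psi(m)m^{it}\ll y\exp(-\LL^{1/2})\qquad(U\le y\le x,\ |t|\le x^2).
\end{equation}
Moreover,
\begin{equation}\label{eq:mobius}
\sum_{k\le U}\frac{\mu(k)R(k)}{k}\ll\exp(-\LL^{1/2}),\qquad
\frac1V+\sum_{k\le U}\frac{\mu(k)R(k)\log k}{k}\ll\exp(-\LL^{1/2}).
\end{equation}
\end{Lem}
\begin{proof}
For $\Re s\ge1-\theta/4$ and $|\Im s|\le x^3$, Littlewood's argument \cite[Theorem 14.2]{Tit}, applied to the zero-free half-plane, gives $1/L(s,\chi\otimes\psi)\ll\exp(\LL^{2/5})$. In degree $2$ the partial fraction expansion gives $(L'/L)(s,\chi\otimes\psi)\ll\LL$ there.

If $\Re s\ge1-2\LL^{-1/4}$ and $p\le W$, then $|p^{-s}|\le2/p$. Removing the Euler factors at $p\le W$, which include all ramified ones, therefore costs at most a power of $\LL$. Hence $\sum_m\alpha(m)\psi(m)m^{-s}$ and, by Cauchy's estimate, its derivative are holomorphic and $O(\exp(\LL^{1/2}))$ for $\Re s\ge1-\LL^{-1/4}$ and $|\Im s|\le2x^2$.

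Apply Perron's formula, truncated at height $\exp(\LL^{2/3})$, and move the contour to $\Re s=1-\LL^{-1/4}$. Since $y^{-\LL^{-1/4}}\le\exp(-\LL^{3/4}/100)$, this proves \eqref{eq:cancel}. Put
\[ M(s)=\sum_k\frac{\mu(k)R(k)}{k^s}=\frac1{\zeta(s)}\prod_{p\le W}(1-p^{-s})^{-1}. \]
The same contour shift for $M(1+s)U^s/s$ and $M'(1+s)U^s/s$ gives \eqref{eq:mobius}, because $M(1)=0$ and $M'(1)=1/V$.
\end{proof}

\subsection{Shifted convolution sums}
We need the following special case of \cite[Theorem 1]{Har}.

\begin{Thm}[Harcos]\label{thm:harcos}
Let $\lambda_1,\lambda_2$ be the normalized Fourier coefficients of two fixed holomorphic or Maass cusp forms, of any level and nebentypus. Let $\Phi$ be a fixed smooth function with compact support in $(0,\infty)$. For positive integers $a,b,h$ with $(a,b)=1$, for $X_1,X_2\ge1$ and for every $\delta>0$,
\[ \sum_{am-bn=h}\lambda_1(m)\lambda_2(n)\Phi\Big(\frac{am}{X_1}\Big)\Phi\Big(\frac{bn}{X_2}\Big)\ll(X_1+X_2)^{1/10}(X_1X_2)^{2/5+\delta}. \]
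The implied constant depends only on $\delta$, $\Phi$ and the two forms.
\end{Thm}

\section{Counting primes with marked predecessor}
The aim of this section is the following estimate. Its strength is that $F$ may be any function of the unmarked part of $p-1$.

\begin{Prop}\label{prop:main}
Given $\Psi$ and $A>0$, there is $K_0$ such that, for every marking $\ba$ of size $K\ge K_0$,
\[ \sum_n\Delta(n)F(n-1)w_\ba(n-1)\ll x\LL^{-A}, \]
uniformly for the $\ba$-invariant functions $F$ with $|F|\le\tau$.
\end{Prop}

We split the primes by Vaughan's identity, and treat the bilinear part by Theorem \ref{thm:typeII}. What remains is a sum of $\lambda_\chi$ against an arbitrary function $F$, and we deal with this first.

\subsection{The linear sums}
\begin{Lem}\label{lem:typeI}
Let $\chi$ be an irreducible character of $G$, and let $\Phi$ be a fixed real smooth function with compact support in $(0,1)$. Let $\gamma$ be supported on the rough $k\le U^2$, with $\gamma(k)\ll\LL\tau(k)$. If $\chi$ has degree $1$, suppose in addition that
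\begin{equation}\label{eq:meanzero}
\sum_k\frac{\gamma(k)\bar\chi(k)}{k}\ll\exp(-\LL^{1/3}).
\end{equation}
Then for every marking $\ba$ of size $K\ge1$ and every $A>0$,
\[ \sum_nR(n)(\gamma*\lambda_\chi)(n)\Phi\Big(\frac nx\Big)F(n-1)w_\ba(n-1)\ll x\LL^{-A}, \]
uniformly for the $\ba$-invariant $F$ with $|F|\le1$.
\end{Lem}

\begin{proof}
We call a term negligible if it is $O(x\LL^{-A})$ for every $A$. Write $\lambda=\lambda_\chi$. By \eqref{eq:nu0} and the Cauchy--Schwarz inequality, replacing $R$ by $\nu_0$ causes a negligible error. Put
\[ b(n)=\nu_0(n)(\gamma*\lambda)(n)\Phi(n/x),\qquad\text{so that }\ b(n)\ll\LL\tau(n)^4. \]

Let $\mc R$ be the set of products of $K$ primes, one from each block of $\ba$, and put $\omega_\ba=\sum_{a\in\ba}\omega_a$. If $h$ is not divisible by the square of a marked prime, then the invariance of $F$ gives
\[ F(h)w_\ba(h)=\sum_{rv=h,\ r\in\mc R}F(v)2^{-\omega_\ba(v)}. \]
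Both sides are at most $1$ in absolute value for every $h$, since $\omega_\ba(v)\ge\omega_\ba(h)-K$. There are $O(x\exp(-\LL^{0.1}))$ excluded values $h\le x$, and by Cauchy--Schwarz their contribution is negligible.

The elements of $\mc R$ are smaller than $W^{1/2}$. After a dyadic subdivision it suffices to bound
\[ S=\sum_{v\le x/Y}\Big|\sum_{r\in\mc R,\ Y<r\le2Y}b(rv+1)\Big|\qquad(1\le Y\le W^{1/2}). \]
By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
S^2\le\frac xY\sum_{r,r'}|\Sigma(r,r')|,\qquad \Sigma(r,r')=\sum_vb(rv+1)\overline{b(r'v+1)},
\end{equation}
where $r,r'$ run over $\mc R\cap(Y,2Y]$.

First consider the pairs with $(r,r')>1$, which include the diagonal. Each $r$ has a common factor with at most $2KY\exp(-\LL^{0.1})$ values of $r'$. Furthermore $2|\Sigma(r,r')|\le\Sigma(r,r)+\Sigma(r',r')$ and
\[ \sum_r\Sigma(r,r)\le\sum_n|b(n)|^2\tau(n-1)\ll x\LL^{O(1)}. \]
These pairs thus contribute $\ll x^2\LL^{O(1)}\exp(-\LL^{0.1})$ to \eqref{eq:CS}. It remains to show that, for every $A$,
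\begin{equation}\label{eq:offdiag}
\Sigma(r,r')\ll xY^{-1}\LL^{-A}\qquad\text{if } r<r'\text{ and }(r,r')=1.
\end{equation}

\emph{Case 1: $\chi$ has degree $2$.} Expand $\nu_0(n)=\sum_{e\mid n}\xi_e$. Each $e$ here is coprime to each $k$ in the support of $\gamma$. By \eqref{eq:hecke},
\[ b(n)=\Phi\Big(\frac nx\Big)\sum_{lm=n}c(l)\lambda(m),\qquad c(l)=\sum_{keg=l,\ g\mid e}\gamma(k)\xi_e\mu(g)\varpi(g)\lambda(e/g). \]
The coefficients $c(l)$ are supported on $l\le U^4$ and bounded by $x^{o(1)}$. Since $(r,r')=1$, there is an integer $v$ with $lm=rv+1$ and $l'm'=r'v+1$ if and only if $r'lm-rl'm'=r'-r$. Hence
\[ \Sigma(r,r')=\sum_{l,l'\le U^4}c(l)\overline{c(l')}\sum_{r'lm-rl'm'=r'-r}\lambda_\chi(m)\lambda_{\bar\chi}(m')\Phi\Big(\frac{lm}x\Big)\Phi\Big(\frac{l'm'}x\Big). \]
Put $g_0=(r'l,rl')$. The inner sum is empty unless $g_0\mid r'-r$. In that case divide the equation by $g_0$, and apply Theorem \ref{thm:harcos} with $X_1=xr'/g_0$ and $X_2=xr/g_0$. As $r,r'\le x^{o(1)}$, we obtain
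\[ \Sigma(r,r')\ll U^8x^{9/10+o(1)}=x^{0.98+o(1)}, \]
which implies \eqref{eq:offdiag}.

\emph{Case 2: $\chi$ has degree $1$.} Put $\tilde\gamma=\gamma\bar\chi$. Then
\[ b(n)=\Phi(n/x)\chi(n)\nu_0(n)\sum_{k\mid n}\tilde\gamma(k). \]
Suppose that $k\mid rv+1$ and $k'\mid r'v+1$, with $k$ and $k'$ rough. Then $(k,k')$ is rough and divides $r'-r$. As $0<r'-r<W$, we have $(k,k')=1$. Conversely, for coprime rough $k,k'$ the two conditions place $v$ in exactly one class modulo $kk'$.

Let $\mathfrak S$ be the mean value of the periodic function $v\mapsto(\chi\nu_0)(rv+1)\overline{(\chi\nu_0)(r'v+1)}$. On expanding $\nu_0$ twice, this function becomes a sum over $e,e'\le U$ of functions that are bounded by $1$ and have period $qee'$. This period is coprime to $kk'$. The support of the term indexed by $e,e'$ has density at most $1/[e,e']$, so $\mathfrak S\ll\LL^3$. Splitting $v$ into classes modulo $qee'kk'$, each with an error $O(1)$, we find
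\[ \Sigma(r,r')=\mathfrak S\int\Phi\Big(\frac{rv+1}x\Big)\Phi\Big(\frac{r'v+1}x\Big)dv\sum_{(k,k')=1}\frac{\tilde\gamma(k)\overline{\tilde\gamma(k')}}{kk'}+O\big(U^8x^{o(1)}\big). \]
The integral is $O(x/Y)$. Any common prime factor of two rough numbers exceeds $W$, so the last sum equals
\[ \Big|\sum_k\frac{\tilde\gamma(k)}k\Big|^2+O\Big(\frac{\LL^{6}}W\Big). \]
Now \eqref{eq:offdiag} follows from \eqref{eq:meanzero}.
\end{proof}

\subsection{The proof of Proposition \ref{prop:main}}
\begin{proof}
The terms with $|F(n-1)|>\LL^{A+4}$ contribute $\ll\LL^{-A-3}\sum_{h\le x}\tau(h)^2\ll x\LL^{-A}$. Discarding them preserves the invariance of $F$. After rescaling $F$ and increasing $A$ we may therefore assume that $|F|\le1$.

Let $\iota_\chi$ be $1$ if $\chi$ has degree $1$, and $0$ otherwise. Except at proper prime powers, which contribute $O(x^{1/2}\LL)$, we have $\Delta=\sum_\chi c_\chi\Delta_\chi$ with
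\[ \Delta_\chi(n)=\big(\Lambda_\chi(n)-\iota_\chi\lambda_\chi(n)/V\big)R(n)\Psi(n/x). \]
Fix $\chi$. Let the superscripts $\flat$ and $\sharp$ denote restriction to arguments $\le U$ and $>U$. At every $n>U$, Vaughan's identity reads
\begin{equation}\label{eq:vaughan}
\Lambda_\chi=\mu_\chi^\flat*(\lambda_\chi\log)-\mu_\chi^\flat*\Lambda_\chi^\flat*\lambda_\chi+\mu_\chi^\sharp*\Lambda_\chi^\sharp*\lambda_\chi.
\end{equation}
It follows from $\mu_\chi*\lambda_\chi=1_{\{1\}}$ and $\Lambda_\chi*\lambda_\chi=\lambda_\chi\log$.

\emph{The linear part.} Put
\[ \gamma_1=\mu_\chi^\flat R,\qquad \gamma_0=-\big(\mu_\chi^\flat\log+\mu_\chi^\flat*\Lambda_\chi^\flat\big)R-\frac{\iota_\chi}{V}1_{\{1\}}. \]
The first two terms of \eqref{eq:vaughan}, together with the model, contribute to $\Delta_\chi(n)$ the amount
\[ R(n)\Psi(n/x)\big((\gamma_1*\lambda_\chi)(n)\log n+(\gamma_0*\lambda_\chi)(n)\big). \]
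Both $\gamma_i$ are supported on the rough $k\le U^2$ and are $O(\LL\tau(k))$. In degree $1$ both satisfy \eqref{eq:meanzero}. For $\gamma_1$ this is the first bound in \eqref{eq:mobius}. For $\gamma_0$ it follows from \eqref{eq:mobius} and
\[ -\sum_k\frac{\gamma_0(k)\bar\chi(k)}k=\frac1V+\sum_{k\le U}\frac{\mu(k)R(k)\log k}k+\sum_{k\le U}\frac{\mu(k)R(k)}k\sum_{l\le U}\frac{\Lambda(l)R(l)}l. \]
Write $\log n=\LL+\log(n/x)$, and apply Lemma \ref{lem:typeI} with $\Phi(t)=\Psi(t)$ and with $\Phi(t)=\Psi(t)\log t$. The linear part contributes $O(x\LL^{-A})$.

\emph{The bilinear part.} The last term of \eqref{eq:vaughan}, multiplied by $R$, equals $\alpha*\beta$, where
\[ (\alpha,\beta)=\begin{cases}\big(\mu_\chi^\sharp R,\ (\Lambda_\chi^\sharp*\lambda_\chi)R\big)&\text{in degree }1;\\[2pt]
\big(\Lambda_\chi^\sharp R,\ (\mu_\chi^\sharp*\lambda_\chi)R\big)&\text{in degree }2.\end{cases} \]
Both sequences are supported on rough numbers exceeding $U$. Up to $x$ we have $|\alpha|\le2\LL$ and $|\beta|\le\LL\tau^3$. The terms with $|\beta(n)|>\LL^B$ contribute
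\[ \ll\LL^{-B}\sum_{mn\le x}|\alpha(m)||\beta(n)|^2\ll x\LL^{O(1)-B}, \]
with an absolute constant in the exponent. We fix $B\ge2$ so that this is $O(x\LL^{-A})$, and discard these terms.

Split the rest into $O(\LL)$ boxes $H_1<m\le2H_1$, $H_2<n\le2H_2$, with $H_1,H_2\ge U$ and $H_1H_2\asymp x$. Separate the variables by means of
\[ \Psi(mn/x)=\int_{\mathbb R}\widetilde\Psi(u)(mn/x)^{iu}\,du. \]
The function $\widetilde\Psi$ decays rapidly, so the range $|u|>\LL$ contributes $O(x\LL^{-A})$. For $|u|\le\LL$, \eqref{eq:cancel} shows that $\alpha(m)m^{iu}$ satisfies \eqref{eq:criterion}, uniformly in $u$ and on every subinterval of $(H_1,2H_1]$. Apply Theorem \ref{thm:typeII} with $\delta=1/100$ and with $A+1$ in place of $A$. If $K$ is large enough, the bilinear part contributes $O(x\LL^{-A})$. As there are only finitely many $\chi$, the proof is complete.
\end{proof}

\begin{Rem}\label{rem:limit}
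For a character of degree at least $3$, Case 1 of Lemma \ref{lem:typeI} would call for a shifted convolution estimate for two $L$-functions of that degree, saving a large power of $\log x$. We know of no such estimate.
\end{Rem}

\section{Primes in arithmetic progression}
We now remove the weight $w_\ba$ by using many markings at once.

\subsection{Removing the marks}\label{sec:remove}
Fix $0<\eta_0<1/4$ and $A>0$. Choose $\Psi$ with support in $[\eta_0/2,1-\eta_0/2]$ and with $\Psi=1$ on $[\eta_0,1-\eta_0]$. Let $K$ be an even number, at least the $K_0$ that Proposition \ref{prop:main} provides for $\Psi$ and $A$. For a fixed $J\ge1$, to be chosen later, take pairwise disjoint markings $\ba_1,\ldots,\ba_J$ of size $K$ and write $w_j=w_{\ba_j}$. Let $\mc J(d)$ be the set of $j$ for which no marked prime of $\ba_j$ divides $d$.

\begin{Prop}\label{prop:remove}
For $x$ sufficiently large there are numbers $S(d)$ with $\sum_{d\le x^{1-\epsilon}}|S(d)|\ll x\LL^{-A}$ such that, for all $d\le x^{1-\epsilon}$,
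\[ |\mc E_C(x;d)|\le\frac{|S(d)|}{\LL}+c_0\Big(\eta_0+(1-\kappa^K)^{|\mc J(d)|}\Big)\frac{\pi(x)}{\varphi(d)}. \]
Here $c_0$ depends only on $E$ and $\epsilon$.
\end{Prop}
\begin{proof}
By the Brun--Titchmarsh inequality, the number of primes $p\le x$ with $p\equiv1\bmod d$ is $O_\epsilon(\pi(x)/\varphi(d))$, and $O_\epsilon(\eta_0\pi(x)/\varphi(d))$ of them lie outside $[\eta_0x,(1-\eta_0)x]$. Also $\log p=\LL+O(1)$ whenever $\Psi(p/x)\ne0$. By Lemma \ref{lem:model} it follows that, for large $x$,
\begin{equation}\label{eq:unsmooth}
\mc E_C(x;d)=\frac1\LL\sum_{n\equiv1\bmod d}\Delta(n)+O_\epsilon\Big(\eta_0\frac{\pi(x)}{\varphi(d)}\Big).
\end{equation}
Into this sum we insert the telescoping identity
\begin{equation}\label{eq:telescope}
1=\prod_{j\in\mc J(d)}(1-w_j)+\sum_{j\in\mc J(d)}w_j\prod_{i\in\mc J(d),\ i<j}(1-w_i),
\end{equation}
evaluated at $n-1$. By \eqref{eq:upper} and \eqref{eq:kappa}, the first term contributes to the sum at most a constant depending on $E$ and $\epsilon$ times
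\[ \Big((1-\kappa^K)^{|\mc J(d)|}+o(1)\Big)\frac{x}{\varphi(d)}. \]
This is uniform in $d$, as there are only $2^J$ possibilities for $\mc J(d)$.

Let $S(d)$ be the contribution of the second term, and choose $\varepsilon_d$ of modulus $1$ with $\varepsilon_dS(d)=|S(d)|$. Then
\[ \sum_{d\le x^{1-\epsilon}}|S(d)|=\sum_{j=1}^J\sum_n\Delta(n)F_j(n-1)w_j(n-1), \]
where
\[ F_j(h)=\sum_{\substack{d\mid h,\ d\le x^{1-\epsilon}\\ j\in\mc J(d)}}\varepsilon_d\prod_{i\in\mc J(d),\ i<j}(1-w_i(h)). \]
Clearly $|F_j|\le\tau$. Let $p$ be a marked prime of $\ba_j$. If $j\in\mc J(d)$, then $d\mid ph$ is equivalent to $d\mid h$. Moreover $w_i(ph)=w_i(h)$ for $i\ne j$. Thus $F_j$ is $\ba_j$-invariant, and Proposition \ref{prop:main} gives the bound for $\sum|S(d)|$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:sparse}}
\begin{proof}
Choose $\eta_0$ with $2c_0\eta_0\le\eta$, which determines $K$. Then choose $J$ with $(1-\kappa^K)^J\le\eta_0$. For large $x$ every $d\in\mc D$ has $|\mc J(d)|=J$. Sum the inequality of Proposition \ref{prop:remove} over $d\in\mc D$.
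\end{proof}

\subsection{The proof of Theorem \ref{thm:EH}}
\begin{proof}
For $D\le x^{\theta/2}$ the result follows from \eqref{eq:smalld}. Let $x^{\theta/2}<D\le x^{1-\epsilon}$, and apply Proposition \ref{prop:remove} with $A=1$ and with $\epsilon/2$ in place of $\epsilon$.

A Poisson variable of mean $\log2$ vanishes with probability $1/2$. By Lemma \ref{lem:poisson}.1, the mean of $(1-\kappa^K)^{|\mc J(d)|}$ over $D<d\le2D$ is therefore $(1-2^{-K}\kappa^K)^J+o(1)$. Using Cauchy--Schwarz and $\sum_{D<d\le2D}\varphi(d)^{-2}\ll1/D$, we get
\[ \frac1{\pi(x)}\sum_{D<d\le2D}|\mc E_C(x;d)|\ll_\epsilon\eta_0+(1-2^{-K}\kappa^K)^{J/2}+o(1), \]
uniformly in $D$. Since $K$ does not depend on $J$, we may let first $x\to\infty$, then $J\to\infty$, and finally $\eta_0\to0$.
\end{proof}

\section{Prime divisors of $p-1$}
\subsection{The proof of Theorem \ref{thm:PD}}
We use size-biased sampling, as Donnelly and Grimmett \cite{DG} did for the integers.

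\begin{proof}
Having chosen $p$, draw the prime factors of $p-1$, counted with multiplicity, one after another without replacement. At each step a remaining factor is drawn with probability proportional to its logarithm. Let $T_i$ be the logarithm of the $i$-th factor drawn, divided by $\log(p-1)$, with $T_i=0$ once the factors are exhausted. Put $T_i'=T_i\log(p-1)/\LL$.

Fix $k\ge1$, and consider a box $\mc B=\prod_{i\le k}(u_i,v_i]$ with pairwise disjoint sides, $u_i>0$ and $\sum v_i<1$. Let $(\ell_1,\ldots,\ell_k)$ run over the tuples of primes with $x^{u_i}<\ell_i\le x^{v_i}$, and put $d=\ell_1\cdots\ell_k$. Since $p-1<x$,
\[ \mathbb P\big((T_1',\ldots,T_k')\in\mc B\big)\ge\frac1{\pi_C(x;1)}\sum_{\ell_1,\ldots,\ell_k}\pi_C(x;d)\prod_{i=1}^k\frac{\log\ell_i}{\log(x/\ell_1\cdots\ell_{i-1})}. \]
The product is at most $1$. The moduli $d$ are distinct, they are at most $x^{\sum v_i}$, all their prime factors exceed a fixed power of $x$, and $\sum1/\varphi(d)=O(1)$. For large $x$, Lemma \ref{lem:delta} gives $\delta_C(d)=\delta_C(1)$. By Theorem \ref{thm:sparse}, replacing $\pi_C(x;d)/\pi_C(x;1)$ by $1/\varphi(d)$ changes the right-hand side by $o(1)$. By the prime number theorem it therefore tends to
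\[ \int_{\mc B}\ \prod_{i=1}^k\frac{dt_i}{1-t_1-\cdots-t_{i-1}}. \]

On the simplex $t_i>0$, $\sum t_i<1$, the integrand is the probability density of the first $k$ terms of \eqref{eq:GEM}. Up to a null set, every open subset of the simplex is a countable disjoint union of boxes of the above kind. By the portmanteau theorem, $(T_1',\ldots,T_k')$ converges in distribution to the first $k$ terms of \eqref{eq:GEM}. The same holds for $(T_1,\ldots,T_k)$, because $\log(p-1)/\LL\to1$ in probability.

Thus $(T_i)_{i\ge1}$ converges in distribution to \eqref{eq:GEM} in the product topology. Both sequences are non-negative with sum $1$ almost surely. For such sequences coordinatewise convergence implies convergence in $\ell^1$, so decreasing rearrangement is continuous. This proves Conjecture \ref{con:PD} for $\mc P_C$. The last assertion follows because the first coordinate of the Poisson--Dirichlet law is at most $1/u$ with probability $\rho(u)$, and $\rho$ is continuous.
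\end{proof}

\subsection{The proof of Theorem \ref{thm:parity}}
\begin{proof}
Write $g(h)=(-1)^{\Omega(h)}$ and keep the set-up of Sect.\,\ref{sec:remove}, with $A=1$. Put
\[ \tilde w_j(h)=w_j(h)\prod_{a\in\ba_j}(-1)^{\omega_a(h)}. \]
Let $h_j$ be the largest divisor of $h$ without marked primes of $\ba_j$. Then $g(h)\tilde w_j(h)=g(h_j)w_j(h)$, unless $h$ is divisible by the square of a marked prime. The exceptional $h$ contribute $o(x)$ to all sums below.

The function $2^{-J}g(h_j)\prod_{i<j}(1-\tilde w_i(h))$ is $\ba_j$-invariant and bounded by $1$. We use \eqref{eq:telescope} with $d=1$ and with $\tilde w_j$ in place of $w_j$. Proposition \ref{prop:main} then gives
\[ \sum_n\Delta(n)g(n-1)=\sum_n\Delta(n)g(n-1)\prod_{j\le J}\big(1-\tilde w_j(n-1)\big)+o(x). \]
The product is non-negative. As $K$ is even, \eqref{eq:upper} and \eqref{eq:kappa} bound the sum on the right by $O\big(((1-(\kappa/2)^K)^J+o(1))x\big)$, with an implied constant independent of $J$. Since $J$ is arbitrary,
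\begin{equation}\label{eq:par}
\sum_n\Delta(n)g(n-1)=o(x).
\end{equation}

It remains to treat the model $V^{-1}\sum_nm_C(n)R(n)\Psi(n/x)g(n-1)$. By \eqref{eq:nu0} we may replace $R$ by $\nu_0$. After expanding $\nu_0$ and fixing $n$ modulo $q$, we are left with sums of $g(h)\Psi((h+1)/x)$ over a class modulo $[q,e]$, where $e\le U$ and $h\equiv-1\bmod e$. The common factor of such a class and its modulus divides $q$. It can be taken out, as $g$ is completely multiplicative. The Bombieri--Vinogradov theorem for Liouville's function \cite{Wolke} states that, for every $B$,
\[ \sum_{k\le x^{1/3}}\max_{(a,k)=1}\max_{y\le x}\Big|\sum_{h\le y,\ h\equiv a\bmod k}g(h)\Big|\ll x\LL^{-B}. \]
By partial summation the model is $o(x)$. Hence \eqref{eq:par} gives
\[ \sum_{p\in\mc P_C}g(p-1)\Psi(p/x)\log p=o(x). \]
The sum in the theorem is therefore $O(\eta_0\pi(x))$ for large $x$, and $\eta_0$ is arbitrary.
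\end{proof}

\section{Earlier work on large moduli and shifted primes}
\subsection{Progressions}
For the set of all primes and a fixed residue class, Bombieri, Friedlander and Iwaniec \cite{BFI} obtained the asymptotic count for almost all moduli up to $x^{1/2+o(1)}$. Murty and Murty \cite{MM} extended the Bombieri--Vinogradov theorem to Chebotarev classes, with a level of at most $1/2$. Splitting conditions in progressions of much larger modulus arise in the work of J\"arviniemi and Ter\"av\"ainen \cite{JT} on composite values of $a^n-b$, where they are the subject of a hypothesis. That application involves Kummer fields of unbounded degree and is not covered by Theorem \ref{thm:EH}.

\subsection{Shifted primes}
Bharadwaj and Rodgers \cite{BR} showed that, under regularity assumptions, level of distribution $1$ implies the Poisson--Dirichlet law. The unconditional law for the set of all primes is due to OpenAI \cite{OA1}. In \cite{OA2,OA3} the same bilinear estimate is combined with a fixed congruence condition on $p$, in order to construct primes with prescribed primitive roots. The markings and the comparison with rough numbers are taken from those papers. In \cite{OA2,OA3} the sieve is fed by the Bombieri--Vinogradov theorem for one particular $F$, which gives no information on a non-abelian condition. Lemma \ref{lem:typeI} takes its place here.

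\subsection{The linear sums}
The use of small prime divisors and Cauchy--Schwarz in \eqref{eq:CS} is the method of Daboussi and K\'atai \cite{Katai}. Bilinear sums of cusp form coefficients at shifted products were reduced to shifted convolution sums by Pitt \cite{Pitt}; see also Assing, Blomer and Li \cite{ABL}. In those papers the cusp form is evaluated at the shifted prime. Here it is evaluated at the prime itself.

\end{document}
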